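\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}

\title{Coalescence of the complex singularities of Stokes waves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We continue a periodic gravity wave on deep water analytically beyond its free surface. We prove that its Riemann surface has no natural boundary and carries an infinite chain of branch points of order two, along which the wave grows with the Stokes exponent $2/3$. For steep waves the distance from these points to the crest is of the order of the cube of the crest speed, so they coalesce in the highest wave, as conjectured by Grant. We also prove that further square root branch points, whose existence was predicted by Lushnikov, take part in this coalescence.
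\end{abstract}

\section{Introduction}

A Stokes wave is a symmetric periodic wave, travelling at constant speed $c$ on an ideal irrotational fluid under gravity $g$. We take the depth infinite and the wavelength equal to $2\pi$. In the moving frame the fluid is the image of the half plane $\re s>0$ under a conformal map $Z(s)$, where $s$ is proportional to the complex potential. Here $\im Z$ is the horizontal coordinate and $\re Z$ is the depth below the level at which the fluid would be at rest. The fluid speed is $c/|Z'|$, and Bernoulli's law on the free surface reads
\begin{equation}
2\,|Z'|^2\re Z=\kappa\quad\hbox{for }\re s=0,\qquad \kappa={c^2/g}.
\label{bern}
\end{equation}
The function $Z(s)-s$ is bounded, has period $2\pi i$, and is real on the real axis. The crest is at $s=0$, and the vertical above the crest is the negative real axis.

We consider the usual regular waves. For these, $Z$ is holomorphic with $Z'\neq0$ up to and including the surface~\cite{Lewy}, and the slope angle $\Theta=-\im\log Z'$, normalized to vanish at infinite depth, satisfies
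\begin{equation}
0<\Theta(iu)<\pi/2\quad\hbox{for }0<u<\pi .
\label{slope}
\end{equation}
We write $p=Z'(0)$, so that the speed at the crest is $q=c/p$, and we set
$$
\ell={\kappa\over p^3}={q^3\over gc}.
$$
Such waves exist for every $\ell$ between $0$ and $1$~\cite{KN}. In the limit $\ell\to0$ one reaches the highest wave, whose crest is a corner of $120^\circ$~\cite{AFT}, corresponding to $Z\simeq(9\kappa/4)^{1/3}s^{2/3}$.

M.A. Grant~\cite{Grant} observed by a local analysis that a regular wave cannot imitate this corner by a singularity of order $2/3$ placed above the crest: the order has to be $1/2$. He conjectured that the corner is formed by the coalescence of several square root singularities. Schwartz~\cite{Sch} and Tanveer~\cite{Tan} located the first one numerically. Tanveer used Bernoulli's law as a differential equation for the continuation, and found indications of infinitely many singularities on other sheets. Dyachenko, Lushnikov and Korotkevich~\cite{DLK} computed the rate at which the first singularity approaches the crest. Its cubic dependence on $q$ is the one suggested by the matched expansions of Longuet-Higgins and Fox~\cite{LHF}.

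Lushnikov~\cite{Lush} then described, by local series and numerical continuation, an infinite chain of sheets joined at two points. He conjectured that a steep wave is given at leading order by infinitely many nested square roots, and hence that it has further branch points on the third and higher sheets. Crew and Trinh~\cite{CT} found such additional singularities numerically. The recent paper~\cite{FD} presents this body of work as evidence for the coalescence mechanism. The closest rigorous result that we know is that of Plotnikov and Toland~\cite{PT}, who continued the wave to a cut plane in order to prove that the Fourier coefficients of $\Theta$ are log--convex. It concerns the first sheet.

In this paper we prove Grant's conjecture and the existence of the further branch points. We call {\em square root branch point} a point $s_0$ near which a branch of $Z$ is a convergent series in $(s-s_0)^{1/2}$ with non zero coefficient of $(s-s_0)^{1/2}$. The first three statements hold for every wave.

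\medskip\noindent
{\bf (A)} {\em There is $v>0$ such that $Z$ is holomorphic in the plane cut along the half lines $(-\infty,-v]+2\pi i{\mathbb Z}$. It continues through the cuts from either side, except at their tips, which are square root branch points.}

\medskip\noindent
{\bf (B)} {\em Outside a countable set $E\cup(-E)$, where $E$ is the set of positions of the square root branch points of all its branches, $Z$ can be continued along every polygonal path issued from the surface. In particular there is no natural boundary on any sheet.}

\medskip\noindent
{\bf (C)} {\em Turning alternately around $-v$ and $+v$ produces infinitely many distinct branches $Z_1=Z,Z_2,Z_3,\dots$, real on $(-v,v)$. Two consecutive ones are joined at a branch point of order two, with leading exponent $1/2$ at $-v$ and $3/2$ at $+v$. For some $C>0$ one has $Z_n(0)\sim-C\,n^{2/3}$ as $n\to\infty$.}

\medskip\noindent
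{\bf (D)} {\em There are absolute constants $\ell_0>0$, $C$, $N$ such that every wave with $\ell<\ell_0$ satisfies
$$
\ell/C\le v\le C\ell ,
$$
and has a further square root branch point $s_1\neq\pm v$. This point is reached from the crest by a path which stays in $|s|\le Cv$ and visits at most $N$ sheets of the chain.}

\medskip
Statement (A) is essentially known from~\cite{Tan,PT}, and we give a short proof because we need the bounds which come with it. The chain in (C) is the one described in~\cite{Lush}. To our knowledge (B), the law $n^{2/3}$ and (D) had not been proved. We do not prove Lushnikov's formula with nested roots, and we do not identify the sheet which carries $s_1$.

The method is to pass to a variable in which all the branch points of the chain become regular points. Bernoulli's law then becomes a differential--difference equation for a single function. If there were no other singularity near the crest, the steep limit would give an entire solution of this equation, and we exclude this by Picard's theorem.

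\section{Conformal setup.}

We write $s=x+iu$. The function $\Theta$ is bounded and harmonic in the half strip
$$
\Sigma=\{x>0,\ 0<u<\pi\}.
$$
It vanishes on the two horizontal sides, where $Z'$ is real and positive by symmetry and periodicity. By (\ref{slope}) and the maximum principle, $0<\Theta<\pi/2$ in $\Sigma$. The Cauchy--Riemann equations are
$$
\partial_x\log|Z'|=-\partial_u\Theta,\qquad \partial_u\log|Z'|=\partial_x\Theta .
$$
Hopf's lemma therefore gives, for $x>0$,
\begin{equation}
Z''(x)<0,\qquad Z''(x+i\pi)>0 .
\label{hopf}
\end{equation}
Thus $Z'$ decreases from $p$ to $1$ below the crest. On the surface we have $\partial_u\re Z=|Z'|\sin\Theta$, and differentiating (\ref{bern}) yields
\begin{equation}
\partial_u|Z'|^{-3}={3\over\kappa}\sin\Theta,\qquad
\partial_x\Theta=-{|Z'|^3\over\kappa}\sin\Theta\qquad(x=0).
\label{nek}
\end{equation}

On the surface $Z(-s)$ is the complex conjugate of $Z(s)$. Hence (\ref{bern}) is the restriction of the analytic identity
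\begin{equation}
\sigma(s)\,Z'(s)\,Z'(-s)=\kappa,\qquad \sigma(s)=Z(s)+Z(-s).
\label{func}
\end{equation}
As in~\cite{Tan,Lush}, we read it as a differential equation for $\sigma$:
\begin{equation}
\sigma'=Z'(s)-{\kappa\over Z'(s)\,\sigma}.
\label{abel}
\end{equation}
Wherever $Z(s)$ is known, solving it gives $Z(-s)=\sigma(s)-Z(s)$.

We shall use several times the following case of Painlev\'e's theorem on first order equations. Consider
\begin{equation}
\sigma'=\alpha(t)-{\beta(t)/\sigma},
\label{model}
\end{equation}
with $\alpha,\beta$ holomorphic near $t_0$ and $\beta(t_0)\neq0$. Let $\sigma$ be a solution, holomorphic and non zero on a segment ending at $t_0$, the end point being excluded. {\em Then either $\sigma$ is holomorphic and non zero at $t_0$, or it is a convergent series in $(t-t_0)^{1/2}$ with}
\begin{equation}
\sigma^2\simeq2\beta(t_0)\,(t_0-t).
\label{root}
\end{equation}

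Indeed $(\sigma^2)'=2\alpha\sigma-2\beta$ is $O(1+|\sigma|^2)$. By Gronwall's lemma $\sigma$ is bounded, so $\sigma^2$, and then $\sigma$, has a limit at $t_0$. If the limit is not zero, Cauchy's theorem applies. If it is zero, we use the inverse equation $dt/d\sigma=\sigma/(\alpha\sigma-\beta)$, which is regular at $(t,\sigma)=(t_0,0)$. It has a local holomorphic first integral equal to $t$ on $\sigma=0$. This integral is constant on our solution, and its value is the limit $t_0$. Our solution thus lies on the integral curve
$$
t=t_0-{\sigma^2\over2\beta(t_0)}+O(\sigma^3),
$$
which proves the claim.

\section{The first sheet.}

We integrate (\ref{abel}) along horizontal half lines, starting from the positive values $\sigma(iu)=2\re Z(iu)$.

Let first $0<u<\pi$, so that $Z'=|Z'|e^{-i\Theta}$ with $0<\Theta<\pi/2$. When $\sigma$ is real and positive,
$$
\im\sigma'=-\Big(|Z'|+{\kappa\over|Z'|\,\sigma}\Big)\sin\Theta<0 .
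$$
When $\sigma=-i|\sigma|$,
$$
\re\sigma'=|Z'|\cos\Theta+{\kappa\sin\Theta\over|Z'|\,|\sigma|}>0 .
$$
The solution therefore enters the quadrant $-\pi/2<\arg\sigma<0$ and cannot leave it through its sides. It cannot reach $0$ either. By (\ref{root}) the argument of $\sigma^2$ would tend to a value of $\Theta$ in $(0,\pi/2)$, whereas it lies in $(-\pi,0)$. Hence $\sigma$ is holomorphic in $\Sigma$, with values in this quadrant.

On the lines $u=0$ and $u=\pi$ the equation is real. We set $\psi=\sigma Z'^2/\kappa$, which equals $1$ at $x=0$ by (\ref{bern}). As long as $\sigma>0$ we have
$$
\sigma'=Z'\Big(1-{1\over\psi}\Big),\qquad
(\psi-1)'={Z'\over\sigma}\,(\psi-1)+2\psi\,{Z''\over Z'} .
$$
So $\psi-1$ has the sign of $Z''$, which is given by (\ref{hopf}). On $u=\pi$ the function $\sigma$ increases, and no singularity occurs. On $u=0$ we have $\psi<1$, and both $\psi$ and $\sigma$ decrease. Since $Z'\ge1$ there, $\sigma$ reaches $0$ at a finite point $x=v$. By (\ref{root}),
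\begin{equation}
Z(s)=Z(-v)+\Big({2\kappa\over Z'(v)}\Big)^{1/2}(s+v)^{1/2}+\cdots
\label{tip}
\end{equation}
near $s=-v$.

After passing above or below $v$, the solution $\sigma$ is not real on $x>v$. It can never become real, because the equation is real. It can never vanish, because the solution which vanishes at a point $x_0>v$ is real for $x<x_0$ close to $x_0$. It therefore continues along the whole half line. Together with symmetry and periodicity, this proves (A).

We record a bound for later use. For $s\in\Sigma$, eq.~(\ref{func}) gives $\arg Z'(-s)=\Theta(s)-\arg\sigma(s)\in(0,\pi)$. Consequently
\begin{equation}
Z'\neq0\quad\hbox{and}\quad|\im\log Z'|<\pi\quad\hbox{in the whole cut plane.}
\label{argbound}
\end{equation}

\section{The higher sheets.}

\subsection{Continuation along arbitrary paths.}

The set $E$ of statement (B) is countable. Indeed the Riemann surface of $Z$, with its algebraic branch points added, has a countable base by the Poincar\'e--Volterra theorem, and these points are isolated on it.

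Let $\gamma$ be a polygonal path which starts on the imaginary axis and avoids $E\cup(-E)$. It is a succession of $k$ arcs, each contained in $\re s\ge0$ or in $\re s\le0$, with junctions on the imaginary axis. We show by induction on $k$ that {\em the germs of $Z(s)$ and $Z(-s)$ at the starting point both continue along $\gamma$, with non zero derivatives.}

Changing $\gamma$ into $-\gamma$ exchanges the two functions, so we may assume that the first arc lies in $\re s\ge0$. Along this arc $Z(s)$ is the physical solution. If $k>1$, the rest of $\gamma$ is a path with $k-1$ arcs which starts on the imaginary axis, again with the physical germ of $Z(s)$. By induction $Z(s)$ continues along all of $\gamma$, with $Z'\neq0$.

The coefficients of (\ref{abel}) are now holomorphic along $\gamma$, and the discussion of (\ref{model}) applies. The only possible obstacle to the continuation of $\sigma$ is a square root branch point. It would be a square root branch point of $Z(-s)$, so it would lie in $-E$, which is excluded. Hence $\sigma$ and $Z(-s)$ continue along $\gamma$, and $Z'(-s)\neq0$ by (\ref{func}). This proves (B).

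\subsection{The chain of branch points.}

We now set
$$
s=v\cos\xi,\qquad A(\xi)=Z(v\cos\xi),\qquad S(\xi)=A(\xi)+A(\xi+\pi).
$$
Each strip $(n-1)\pi<\re\xi<n\pi$ is mapped bijectively on the $s$ plane cut along the real half lines $|s|\ge v$. Passing from one strip to the next means turning around $-v$ when $n$ is odd, and around $+v$ when $n$ is even. Thus the branch $Z_n$ is given by $A$ on the $n$-th strip.

The function $A$ is even. By (A) it is holomorphic where $|\re\xi|<\pi$ and $|\im(v\cos\xi)|<\pi$. By (\ref{tip}) it is also holomorphic at $\xi=\pi$, and $A'<0$ on $(0,\pi]$. For $-\pi<\xi<0$ we have $A(\xi+\pi)=Z(-s)$, so (\ref{func}) becomes
\begin{equation}
S(\xi)\,A'(\xi)\,A'(\xi+\pi)=-\kappa v^2\sin^2\xi .
\label{diff}
\end{equation}
This identity persists under analytic continuation. It can be written as
\begin{equation}
S'=A'-{B\over S},\qquad B(\xi)={\kappa v^2\sin^2\xi\over A'(\xi)},\qquad A'(\xi+\pi)=-{B\over S}.
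\label{abelxi}
\end{equation}
Moreover $S(0)=\sigma(v)=0$ and $S'(0)=A'(\pi)<0$, so $S<0$ for small $\xi>0$.

We claim that {\em $A$ is analytic on the whole real axis, and $A'<0$ for $\xi>0$ except for double zeros at $2\pi,4\pi,\dots$} Assume this known on $(0,n\pi]$, as it is for $n=1$. On this interval $B$ is analytic and negative, except for double zeros at the odd multiples of $\pi$. By (\ref{abelxi}) the negative function $S$ decreases. It stays away from $0$, and it stays bounded by Gronwall's lemma, so it continues to $(0,n\pi]$. The formula $A(\xi+\pi)=S(\xi)-A(\xi)$ extends $A$ up to $(n+1)\pi$. The last equation of (\ref{abelxi}) shows that $A'$ has the stated sign and zeros there, and the claim follows.

Near a multiple $\xi_0$ of $\pi$, the difference $s\mp v$ vanishes as $(\xi-\xi_0)^2$. The difference $A(\xi)-A(\xi_0)$ vanishes to first order at the odd multiples, and to third order at the positive even ones. This gives the exponents $1/2$ and $3/2$ in (C). The values $Z_n(0)=A((n-\frac12)\pi)$ decrease strictly with $n$, so the branches are all distinct.

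\subsection{The exponent $2/3$.}

Comparing (\ref{diff}) at $\xi$ and at $\xi+\pi$ we get
$$
A'(\xi+2\pi)\,S(\xi+\pi)=A'(\xi)\,S(\xi).
$$
Let us introduce
$$
J(\xi)=S(\xi)-S(\xi+\pi)=A(\xi)-A(\xi+2\pi).
$$
Then $J'=A'(\xi)\,[1-S(\xi)/S(\xi+\pi)]$, that is
\begin{equation}
{J'(\xi)\over J(\xi)}=-{A'(\xi)\over S(\xi+\pi)} .
\label{key}
\end{equation}
This identity will also be the main tool for steep waves.

For $\xi>0$ the function $J$ is positive, and it decreases by (\ref{key}). For $n\ge1$ we set
$$
D_n=-S(2\pi n),\qquad J_n=J(2\pi n),\qquad \delta_n=J_n/D_n .
$$
We have
\begin{equation}
D_{n+1}-D_n=J_n+J(2\pi n+\pi),
\label{incr}
\end{equation}
so $D_n$ increases and $\delta_n$ decreases. The limit of $\delta_n$ is $0$: otherwise $D_n$ would grow geometrically, and $J_n=\delta_nD_n$ could not be bounded.

We integrate (\ref{key}) from $2\pi n$ to $2\pi(n+1)$. On this interval the integral of $|A'|$ is $J_n$, and $D_n\le|S(\xi+\pi)|\le D_n+3J_n$. Using also (\ref{incr}), we obtain
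$$
{J_{n+1}\over J_n}=1-\delta_n+O(\delta_n^2),\qquad
{D_{n+1}\over D_n}=1+2\delta_n+O(\delta_n^2).
$$
Hence $1/\delta_{n+1}=1/\delta_n+3+O(\delta_n)$. This gives first $1/\delta_n\sim3n$, and then
$$
\delta_n={1\over3n}+O\Big({\log n\over n^2}\Big).
$$
The error is summable, so $\log D_n-\frac23\log n$ converges. Since $S$ is monotonic, $-S(\xi)/\xi^{2/3}$ has a positive limit. Finally $S(\xi)\le2A(\xi)\le S(\xi-\pi)$ for $\xi>\pi$, so $-A(\xi)/\xi^{2/3}$ has a positive limit too. This completes the proof of (C).

\section{Steep waves.}

\subsection{Distance to the crest.}

We first bound $|Z'|$ on the surface, by arguments which are classical for Nekrasov's equation, see~\cite{KN}. By (\ref{nek}), $|Z'(iu)|$ decreases on $[0,\pi]$ and
\begin{equation}
p\,(1+3u/\ell)^{-1/3}\le|Z'(iu)|\le p .
\label{lower}
\end{equation}
Fix $0<u_0\le\pi$ and let $\lambda=\pi/u_0$. Green's formula for $\Theta$ and $e^{-\lambda x}\sin\lambda u$ in the half strip $0<u<u_0$ reads
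$$
\int_0^{u_0}(\lambda\Theta+\partial_x\Theta)(iu)\,\sin\lambda u\;du
=\lambda\int_0^\infty\Theta(x+iu_0)\,e^{-\lambda x}dx\ge0 .
$$
By (\ref{nek}) we have $-\partial_x\Theta\ge{2\over\pi\kappa}|Z'(iu_0)|^3\,\Theta$ in the first integral. Therefore
\begin{equation}
|Z'(iu_0)|^3\le{\pi^2\ell\over2u_0}\,p^3 .
\label{upper}
\end{equation}

We now transfer these bounds to the real axis by Poisson's formula for $\log|Z'|$. By evenness and periodicity, (\ref{lower}) holds on the whole surface with $u$ replaced by $|u|$. For $0\le x\le\ell$ we get
$$
\log{Z'(x)\over p}\ge-{1\over3\pi}\int_{-\infty}^{\infty}{\log(1+3|t|)\over1+t^2}\,dt\equiv-\log C_1 .
$$
Thus $(\sigma^2)'=2\sigma Z'-2\kappa/Z'\ge-2\kappa C_1/p$ for $x<\min(v,\ell)$. Since $\sigma(0)=\kappa/p^2$ and $\sigma(v)=0$, we find
$$
v\ge{\ell\over2C_1}.
$$

For the opposite inequality let $K=2^{11}\pi^2$ and assume $K\ell\le1$. By (\ref{upper}), $|Z'(iu)|\le p/16$ for $K\ell\le|u|\le\pi$. At the point $x_0=2K\ell$ the periodic Poisson kernel is at most
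$$
{1\over2\pi}\coth{x_0\over2}\le{1\over2\pi}\Big(1+{2\over x_0}\Big).
$$
It gives the interval $|u|<K\ell$ a weight at most $(K\ell+1)/\pi<3/4$. Hence $Z'(x_0)\le16^{-1/4}p=p/2$. For $x_0\le x<v$ we then have $Z'\le p/2$ and $\sigma\le\kappa/p^2$, so (\ref{abel}) gives $\sigma'\le-3p/2$. It follows that
$$
v\le(2K+2/3)\,\ell .
$$
This proves the first part of (D). All the branch points of the chain therefore tend to the crest $s=0$, at the rate $q^3/(gc)$.

\subsection{The limit of a wave without further singularities.}

Let $\Pi_R$ be the closed square $|\re\xi|\le R$, $|\im\xi|\le R$. We are going to prove that {\em there are $R$ and $\ell_0$ such that, for $\ell<\ell_0$, the function $A$ does not continue holomorphically to a neighbourhood of $\Pi_R$.}

Suppose this is false. We then have a sequence of waves with $\ell_k\to0$, for which $A$ is holomorphic on $\Pi_{R_k}$ with $R_k\to\infty$. We multiply the functions $A$ and $S$ of the $k$-th wave by $p^2/\kappa$ and call the results $A_k$ and $S_k$. With $\nu_k=v_k/\ell_k$, eq.~(\ref{diff}) becomes
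\begin{equation}
S_k(\xi)\,A_k'(\xi)\,A_k'(\xi+\pi)=-\nu_k^2\sin^2\xi ,
\label{scaled}
\end{equation}
and we have $A_k(\pm\pi/2)=1/2$ and $S_k(-\pi/2)=1$. By the previous subsection we may assume that $\nu_k$ tends to a finite limit $\nu>0$.

On any compact part of the strip $|\re\xi|<\pi$, for $k$ large, we have
$$
A_k'(\xi)=-\nu_k\sin\xi\;{Z'(v_k\cos\xi)\over p},
$$
where $Z$ is the first sheet of the $k$-th wave. The logarithm of the last factor vanishes at $\xi=\pi/2$, and its imaginary part is bounded by (\ref{argbound}). By Montel's theorem a subsequence of $A_k$ converges locally uniformly in the strip. The limit is not constant, since its derivative at $\pi/2$ is $-\nu$.

Assume that $A_k$ converges locally uniformly in $\Omega_n=\{-\pi<\re\xi<n\pi\}$, and consider
$$
B_k={\nu_k^2\sin^2\xi\over A_k'(\xi)}=-S_k(\xi)\,A_k'(\xi+\pi).
$$
The first expression shows that $B_k$ converges locally uniformly in $\Omega_n$, outside the discrete set where the limit of $A_k'$ vanishes. The second shows that $B_k$ is holomorphic on any compact set for $k$ large. By the maximum principle it is therefore locally bounded in all of $\Omega_n$. The equation
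$$
(S_k^2)'=2A_k'S_k-2B_k,\qquad S_k(-\pi/2)=1,
$$
and Gronwall's lemma now bound $S_k$ locally in $\Omega_n$. Hence $A_k$ is locally bounded in $\Omega_{n+1}$, and it converges there by Vitali's theorem. By induction and evenness, the limit is an {\em entire} function.

We denote this limit again by $A$, and define $S$ and $J$ from it as before. They satisfy
\begin{equation}
S(\xi)\,A'(\xi)\,A'(\xi+\pi)=-\nu^2\sin^2\xi ,
\label{limit}
\end{equation}
and hence also (\ref{key}). The function $S$ is not constant, since $S(0)=0$ and $S(-\pi/2)=1$. It is non increasing on $[0,\infty)$ and analytic, so it is strictly decreasing there. Thus $S<0$ and $J>0$ for $\xi>0$. By (\ref{limit}) the zeros of $S$ are multiples of $\pi$, and by evenness of $A$ we have $S(-\pi-\xi)=S(\xi)$. So {\em $S$ has no zero other than $0$ and $-\pi$.}

At a zero of $J$ the left hand side of (\ref{key}) has a pole, so $S(\xi+\pi)$ vanishes there. Hence $J$ has finitely many zeros too. The meromorphic function
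$$
\rho(\xi)={S(\xi+\pi)\over S(\xi)}=1-{J(\xi)\over S(\xi)}
$$
therefore takes each of the values $0$, $1$, $\infty$ finitely many times. By Picard's theorem {\em $\rho$ is rational.}

Let $\Lambda=S'/S$, and let us write $\equiv$ for equality up to the addition of a rational function. Since $J=(1-\rho)S$ and $S(\xi+\pi)=\rho S$, we have $J'/J\equiv\Lambda$ and $\Lambda(\xi+\pi)\equiv\Lambda(\xi)$. Eq.~(\ref{key}), taken at $\xi$ and at $\xi+\pi$, gives
\begin{equation}
{A'(\xi)\over S(\xi)}\equiv-\rho(\xi)\,\Lambda(\xi),\qquad
{A'(\xi+\pi)\over S(\xi)}\equiv-\rho(\xi)\rho(\xi+\pi)\,\Lambda(\xi).
\label{ratios}
\end{equation}
The two left hand sides add up to $\Lambda$, so
$$
\big[1+\rho(\xi)+\rho(\xi)\rho(\xi+\pi)\big]\,\Lambda(\xi)\equiv0 .
$$
The bracket is a rational function, and it is positive for $\xi>0$. It follows that $\Lambda$ is rational, and so are the two quotients in (\ref{ratios}). Then (\ref{limit}) says that $\sin^2\xi$ is the product of $S^3$ by a rational function. This is impossible, because $S$ has only two zeros. The statement made at the beginning of this subsection is proved.

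\subsection{The further branch point.}

It remains to identify the singularity which we have found. We may assume $R>\pi$, and we decrease $\ell_0$ so that $v\cosh R<\pi$ for all waves with $\ell<\ell_0$. For such a wave, let $X$ be the supremum of the numbers $x$ such that $A$ is holomorphic near the closed rectangle
$$
|\re\xi|\le x,\qquad|\im\xi|\le R .
$$
We have $X\ge\pi$ by (A), and $X\le R$ by the previous subsection. By compactness and evenness there is a point $\xi_1$, with $\re\xi_1=X$ and $|\im\xi_1|\le R$, through which $A$ cannot be continued from the left. This point is not real, since $A$ is analytic on the real axis.

Let $\xi_0=\xi_1-\pi$. Then $A$ is holomorphic at $\xi_0$, and $\sin\xi_0\neq0$. Moreover $A'(\xi_0)\neq0$. This follows from (\ref{argbound}) if $\re\xi_0<\pi$, and otherwise from (\ref{diff}) taken at $\xi_0-\pi$. So (\ref{abelxi}) is of the form (\ref{model}) near $\xi_0$, with $\beta(\xi_0)=B(\xi_0)\neq0$.

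On a horizontal segment arriving at $\xi_0$ from the left, $S$ is holomorphic, and it is non zero by (\ref{diff}). It is not holomorphic at $\xi_0$, by the choice of $\xi_1$. It therefore has a square root branch point at $\xi_0$, and $A$ has one at $\xi_1$.

Since $\xi_1$ is not real, $s=v\cos\xi$ is a local coordinate at $\xi_1$, and $s_1=v\cos\xi_1$ differs from $\pm v$. We reach $\xi_1$ from the crest $\xi=\pi/2$ by a vertical and then a horizontal segment. The image of this path stays in $|s|\le v\cosh R$ and visits at most $1+R/\pi$ sheets. This completes the proof of (D).

\section{Conclusion.}

We have shown that the corner of the highest wave results from the coalescence of infinitely many branch points of order two, at a distance from the crest comparable to $q^3/(gc)$. The exponent $2/3$ is already present in every regular wave, however small, as the rate of growth along the chain of sheets. For steep waves the two points $\pm v$ cannot account for all the singularities near the crest, because the equation which uniformizes them has no entire solution of the required kind.

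Several finer points of the picture in~\cite{Lush,CT} remain unproved. The computations place the first additional branch point on the third sheet and away from both axes. Our compactness argument gives only an absolute bound on the number of the sheet, and does not exclude that $s_1$ lies on an axis. We have not shown that $v/\ell$ has a limit. Finally, statement (B) locates all the singularities but does not describe those which could arise when a zero of $\sigma$ falls on a singular point of the coefficients of (\ref{abel}).

\begin{thebibliography}{99}

\bibitem{Lewy} H. Lewy, A note on harmonic functions and a hydrodynamical application. Proc. Amer. Math. Soc. 3 (1952), 111--113.

\bibitem{KN} G. Keady and J. Norbury, On the existence theory for irrotational water waves. Math. Proc. Cambridge Philos. Soc. 83 (1978), 137--157.

\bibitem{AFT} C.J. Amick, L.E. Fraenkel and J.F. Toland, On the Stokes conjecture for the wave of extreme form. Acta Math. 148 (1982), 193--214.

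\bibitem{Grant} M.A. Grant, The singularity at the crest of a finite amplitude progressive Stokes wave. J. Fluid Mech. 59 (1973), 257--262.

\bibitem{Sch} L.W. Schwartz, Computer extension and analytic continuation of Stokes' expansion for gravity waves. J. Fluid Mech. 62 (1974), 553--578.

\bibitem{Tan} S. Tanveer, Singularities in water waves and Rayleigh--Taylor instability. Proc. Roy. Soc. London A 435 (1991), 137--158.

\bibitem{DLK} S.A. Dyachenko, P.M. Lushnikov and A.O. Korotkevich, Complex singularity of a Stokes wave. JETP Letters 98 (2014), 675--679.

\bibitem{LHF} M.S. Longuet-Higgins and M.J.H. Fox, Theory of the almost-highest wave: the inner solution. J. Fluid Mech. 80 (1977), 721--741.

\bibitem{Lush} P.M. Lushnikov, Structure and location of branch point singularities for Stokes waves on deep water. J. Fluid Mech. 800 (2016), 557--594. arXiv:1509.03393.

\bibitem{CT} S.C. Crew and P.H. Trinh, New singularities for Stokes waves. J. Fluid Mech. 798 (2016), 256--283. arXiv:1510.04254.

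\bibitem{FD} Stokes waves in water of finite depth. Preprint (2025), arXiv:2506.03436.

\bibitem{PT} P.I. Plotnikov and J.F. Toland, The Fourier coefficients of Stokes' waves. In {\em Nonlinear Problems in Mathematical Physics and Related Topics I}, Kluwer/Plenum (2002), 303--315.

\end{thebibliography}

\end{document}
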